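\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ran}{\mathbb{R}_{\mathrm{an,exp}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\title{On the Ordering of $\Ran$-definable Germs:\\ A Proof of Skolem's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
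\maketitle

\begin{abstract}
The germs at $+\infty$ built from $1$ and $x$ by addition, multiplication and exponentiation are well ordered by eventual dominance. We prove Skolem's conjecture of 1956 that their order type is $\eps_0$. The same holds if $x$ is replaced by finitely many $\Ran$-definable germs which tend to $+\infty$. We also find the exact order type below every exponential tower: the Skolem functions below $2^x, 2^{2^x}, 2^{2^{2^x}},\dots$ have order type $\omega^\omega,\omega^{\omega^\omega},\omega^{\omega^{\omega^\omega}},\dots$ respectively. The idea is to measure the distances between such functions by a second well ordered set of germs, made of the partial derivatives of the three operations.
\end{abstract}

\section*{Introduction}

The structure $\Ran$ is o-minimal \cite{DMM94}, so any two of its unary definable functions can be compared near $+\infty$. The preparation theorems of Lion and Rolin \cite{LR}, Van den Dries and Speissegger \cite{DS} and Opris \cite{Op} describe a single definable function layer by layer. In \cite{Op} the layers are counted by the exponential number and by the order of a logarithmic scale. This paper is about a classical question which concerns all layers at once: how long is the scale of growth that one obtains by iterating the basic operations?

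The set $\Sk$ of \emph{Skolem functions} is the smallest set of germs at $+\infty$ which contains $1$ and $x$ and is closed under $f+g$, $fg$ and $f^g$. Put
$$2_0(x):=x,\quad 2_{n+1}(x):=2^{2_n(x)},\qquad \omega_0:=1,\quad \omega_{n+1}:=\omega^{\omega_n},\qquad \eps_0:=\sup_n\omega_n.$$
Skolem \cite{Sk} found a subset of $\Sk$ of order type $\eps_0$ and conjectured that $\Sk$ itself is well ordered of type $\eps_0$. Ehrenfeucht \cite{Eh} deduced from Kruskal's tree theorem that $\Sk$ is well ordered. Levitz \cite{Le} bounded its order type by the least ordinal $\alpha$ with $\eps_\alpha=\alpha$. Van den Dries and Levitz \cite{DL} showed that the part below $2^{2^x}$ has order type $\omega^{\omega^\omega}$. Berarducci and Mamino \cite{BM} bounded the part below $2^{n^x}$ by a tower of $\omega$'s whose height grows with $n$, and so obtained the bound $\eps_0$ below $2^{x^x}$. To our knowledge this is the longest initial segment for which the bound $\eps_0$ was known.

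\medskip
\noindent{\bf Example}\\
{\it All the functions
$$(x+1)^x,\qquad ((x+1)^x+1)^x,\qquad (((x+1)^x+1)^x+1)^x,\qquad\dots$$
lie below $2^{2^x}$.}
\medskip

So the number of nested exponentiations is unbounded even in a short initial segment. An induction on this number which loses an ordinal exponentiation at each step cannot stay below $\eps_0$. We therefore study the distances between the functions instead of the terms which define them.

Let $\Sigma$ be a nonempty finite set of $\Ran$-definable germs which tend to $+\infty$. Let $S=S(\Sigma)$ be the closure of $\Sigma\cup\{1\}$ under $f+g$, $fg$ and $f^g$, so that $\Sk=S(\{x\})$. Let $D$ be the multiplicative monoid generated by $S$, the germs $\log\sigma$ with $\sigma\in\Sigma$, and the germs $h^{g-1}$ with $g,h\in S$ and $g$ unbounded. This set is still well ordered. It contains the orders of magnitude of the partial derivatives $gh^{g-1}$ and $h^g\log h$ of $h^g$.

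\medskip
\noindent{\bf Theorem A}\\
{\it Let $f_0<f_1<\dots$ be elements of $S$. Then there is $k$ such that the differences $f_n-f_k$, $n\ge k$, form a cofinal subset of a convex additive group of germs, and this convex group is generated by elements of $D$.}

\medskip
\noindent{\bf Example}\\
{\it For $f_n=(2^x+n)^x$ and $n\geq 1$ we have $f_n-f_0\sim n\cdot x\,(2^x)^{x-1}$, and $x\,(2^x)^{x-1}\in D$.}
\medskip

Theorem A reduces the order type of $S$ to the order type of the orders of magnitude in $D$. We bound the latter in all intervals $[\eps,s\eps]$, uniformly in the germ $\eps$. Taking logarithms turns the problem for the ratio $e^s$ into a problem for the ratio $s$, and this costs one ordinal exponentiation. The result is our main theorem.

\medskip
\noindent{\bf Theorem B}\\
{\it The set $S(\Sigma)$ has order type $\eps_0$. In particular Skolem's conjecture is true.}
\medskip

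For $\Sk$ a preparation with the single logarithm $\log x$ gives a better start for the induction, and the bounds become sharp.

\medskip
\noindent{\bf Theorem C}\\
{\it For every $n\in\N_0$ the set of Skolem functions below $2_n(x)$ has order type $\omega_{n+1}$.}
\medskip

The cases $n\le1$ are elementary and $n=2$ is the theorem of \cite{DL}. The case $n=3$ already shows that the segment below $2^{x^x}$ has order type less than $\omega_4$.

Several ingredients come from earlier work. Bounding an order type through the archimedean classes which occur, and using natural sums and products for this, goes back to \cite{Le,DL,BM}. The main theorem of \cite{BM} says that the asymptotic classes within an archimedean class of $\Sk$ have order type $\omega$. It follows from Theorem A, and it is the closest precursor of that theorem in statement and in method. Series expansions of Skolem functions related to Proposition \ref{3.7} are studied in \cite{DL,BM}. The new points are the monoid $D$ and the induction over intervals of a fixed ratio. The preparation theorems of \cite{LR,DS,Op} are the model for Proposition \ref{3.7}, but no proof below depends on them.

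The preliminary section lists the results that we quote. Section 1 introduces the sets of germs that we need. Section 2 proves Theorem A and a logarithmic companion. Section 3 contains the ordinal estimates and the proofs of Theorems B and C.

\section*{Preliminaries}

\subsection*{Germs}

Let $\HH$ be the ordered field of germs at $+\infty$ of $\Ran$-definable functions. It is closed under $\exp$ and under $\log$ of positive elements. Write $\exp_n$ and $\log_n$ for the iterates. Every germ in $\HH$ is bounded by some $\exp_n(x)$; see \cite{DMM94}.

We write $f\preceq g$ if $|f|\le N|g|$ for some $N\in\N$, and $f\prec g$ if $N|f|<|g|$ for all $N\in\N$. We write $f\asymp g$ if $f\preceq g\preceq f$, and $f\sim g$ if $f-g\prec g$. A germ $f\succ1$ is \emph{infinite}. The \emph{class} of a positive germ is its $\asymp$-class, and classes are ordered by $\prec$. Put
$$\OO:=\{f\mid f\preceq1\},\qquad \oo:=\{f\mid f\prec1\}.$$

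The convex subgroups of $(\HH,+)$ are $\OO$-modules and form a chain. If $W$ is one and $a\notin W$, then $W\subset a\oo$. If $W\subset\oo$, then $1+W$ is a convex subgroup of the multiplicative group $\HH_{>0}$ and $\log(1+W)=W$.

\subsection*{Well Ordered Sets}

We denote the natural sum and product of ordinals by $\oplus$ and $\otimes$.

\medskip
\noindent{\bf Fact 1} (Higman \cite{Hi}). {\it Let a linearly ordered set carry finitely many operations. Suppose that each is weakly increasing in each argument and has value at least as large as each argument. Then the closure of a finite subset is well ordered.}

\medskip
\noindent{\bf Fact 2} (Neumann \cite{Ne}). {\it Let $X,Y$ be well ordered subsets of an ordered abelian group. Each element of the group equals $u+v$ for only finitely many $(u,v)\in X\times Y$. If the elements of $X$ are positive, then the set of finite sums of elements of $X$ is well ordered, and each element of the group has only finitely many representations as such a sum.}

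\medskip
\noindent{\bf Fact 3} (Carruth \cite{Ca}, de Jongh and Parikh \cite{JP}). {\it Let $X,Y$ be well ordered subsets of a linear order, of types $\alpha,\beta$. Then $X\cup Y$ is well ordered of type at most $\alpha\oplus\beta$. The image of a map from $X\times Y$ to a linear order which is weakly increasing in each argument is well ordered of type at most $\alpha\otimes\beta$.}
\medskip

The ordinals below $\omega^\alpha$ are closed under $\oplus$. Those below $\omega^{\omega^\alpha}$ are closed under $\oplus$ and $\otimes$, hence also under ordinary sums and products. Every sequence in a well ordered set has a weakly increasing subsequence.

\subsection*{Transseries}

Let $\TT$ be the field of logarithmic-exponential series. Its elements are series with real coefficients and reverse well ordered support in an ordered group of monomials, and $\ell_m:=\log_m(x)$ is a monomial for every $m\in\N_0$. A series is \emph{purely infinite} if all its monomials are $>1$.

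\medskip
\noindent{\bf Fact 4} (Van den Dries, Macintyre and Marker \cite{DMM97,DMM01}). {\it There is an embedding $\HH\to\TT$ of ordered exponential fields which fixes $\R$ and $x$. Moreover:
\begin{itemize}
\item[(1)] The monomials are exactly the exponentials of the purely infinite series. For $u\prec1$ the elements $\exp(u)$ and $\log(1+u)$ are given by their Taylor series.
\item[(2)] $\TT$ is the union of an increasing chain of subfields $\TT_m\supset\R(\ell_m)$, the logarithm-free series in $\ell_m$. Each $\TT_m$ is closed under $\exp$ and under $\log$ of positive elements $\asymp1$. Every positive infinite element of $\TT_m$ exceeds $\ell_m^r$ for some real $r>0$.
\end{itemize}}

We regard $\HH$ as a subfield of $\TT$. Fact 4 is used only in Sections 3.3 and 3.4.

\subsection*{Notations}

We put $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. For a well ordered $X\subset\HH$ let $\ot(X)$ be its order type. For a convex subgroup $E$ let $\ot(X \bmod E)$ be the order type of the image of $X$ in $\HH/E$. It does not increase when $E$ is enlarged.

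\subsection*{Convention}

\emph{Subgroup} means convex subgroup of $(\HH,+)$ unless stated otherwise. The subgroup \emph{generated} by a set is the smallest convex subgroup containing it.

\section{Skolem Classes and their Multipliers}

We fix a nonempty finite set $\Sigma\subset\HH$ of positive infinite germs and write $S=S(\Sigma)$.

\begin{rem}\label{1.1}
The following holds.
\begin{itemize}
\item[(1)] $S$ is well ordered, and its bounded elements are the positive integers.
\item[(2)] Every $f\in S\setminus(\Sigma\cup\{1\})$ has one of the following forms, with constituents in $S$ that are smaller than $f$: a \emph{sum} $p+q$; a \emph{product} $pq$ with $p,q\ge2$; a \emph{power} $h^g$ with $h\ge2$ and $g$ infinite. In the last two cases the constituents are at most $f/2$.
\end{itemize}
\end{rem}

\pf The set $S\setminus\{1\}$ is the closure of $\Sigma\cup\{2\}$ under $f+1$, $f+g$, $fg$ and $f^g$. On the germs $\ge2$ these operations satisfy the hypothesis of Fact 1, so $S$ is well ordered.

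A shortest term for $f\notin\Sigma\cup\{1\}$ writes $f$ as $p+q$, as $pq$ with $p,q\ge2$, or as $h^g$ with $h,g\ge2$. By induction along $S$ the bounded elements are integers. If $g\geq 2$ is an integer, then $h^g=h\cdot h^{g-1}$ is a product. The inequalities are clear. \epf

\begin{defn}\label{1.2}
In (a) and (b), $\sigma$ ranges over $\Sigma$, $h$ over $S\setminus\{1\}$, and $g$ over the infinite elements of $S$.
\begin{itemize}
\item[(a)] The set $D$ of {\bf multipliers} is the multiplicative monoid generated by $S$ and the germs $\log\sigma$ and $h^{g-1}$.
\item[(b)] The set $T$ of {\bf logarithmic terms} consists of the germs $\log\sigma$, $\log\log\sigma$ and $(g-j)\log h$ with $j\in\{0,1\}$.
\item[(c)] $\Lambda$ is the set of finite sums of elements of $T$, including $0$.
\item[(d)] $\Gamma$ is the union of the sets $S$, $S\log\sigma$ and $S\log\log\sigma$ for $\sigma\in\Sigma$.
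\end{itemize}
\end{defn}

\begin{rem}\label{1.3}
The following holds.
\begin{itemize}
\item[(1)] $D$, $T$, $\Lambda$ and $\Gamma$ are well ordered. The elements of $D$ are $\ge1$, those of $T$ are positive and infinite, and $S\cdot\Gamma\subset\Gamma$.
\item[(2)] For $h\in S\setminus\{1\}$ the germ $\log h$ lies in the class of an element of $S$ or of some $S\log\sigma$, hence of an element of $D$. Every element of $T$ lies in the class of an element of $\Gamma$.
\item[(3)] $\log d\in\Lambda+\OO$ for every $d\in D$.
\end{itemize}
\end{rem}

\pf (1) follows from Facts 2 and 3; for $D$ apply Fact 2 in the multiplicative group.

For (2) use induction along $S$ and Remark \ref{1.1}(2). The claim is clear for $2$ and for elements of $\Sigma$. If $p\ge q$ and $p\ge2$, then $\log(p+q)\asymp\log p\asymp\log(pq)$. Finally $\log(h^g)=g\log h$.

It suffices to check (3) on the generators of $D$. It is clear for $\log\sigma$ and $h^{g-1}$. On $S$ it follows by the same induction, since $\log(p+q)\in\log p+\OO$ for $p\ge q$. \epf

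\section{Increasing Sequences}

In this section \emph{sequence} means weakly increasing sequence in $\HH$.

\subsection{Widths}

\begin{defn}\label{2.1}
Let $(a_n)$ be a sequence.
\begin{itemize}
\item[(a)] Its {\bf cut} is $A:=\{y\in\HH\mid y\le a_n\text{ for some }n\}$. The {\bf stabilizer} of $A$ is the subgroup $\St(A):=\{w\in\HH\mid A+w=A\}$.
\item[(b)] The sequence has {\bf width} $W$, where $W$ is a subgroup, if for some $k$ the set $\{a_n\mid n\ge k\}$ is a cofinal subset of $a_k+W$.
\item[(c)] A sequence of positive germs is {\bf doubling} if for every $n$ there is $m$ with $a_m\ge2a_n$.
\end{itemize}
\end{defn}

Cuts as in (b) are known in valuation theory as ball cuts. An eventually constant sequence has width $\{0\}$.

\begin{rem}\label{2.2}
The following is immediate from the definitions.
\begin{itemize}
\item[(1)] A sequence has width $W$ if and only if its cut is the downward closure of a coset of $W$. So having width $W$ depends only on the cut, and so does being doubling.
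\item[(2)] If $W\subset\St(A)$ is a subgroup and the sequence lies eventually in one coset of $W$, then it has width $W$.
\item[(3)] A doubling sequence has a width, namely the subgroup generated by its members.
\item[(4)] Let $X$ be well ordered. The cut $A$ of a sequence in $X$ is determined by the initial segment $A\cap X$. So these cuts are well ordered by inclusion.
\end{itemize}
\end{rem}

\begin{lem}\label{2.3}
Let $(a_n)$ and $(b_n)$ have widths $V$ and $W$. Let $k$ be large and put $a:=a_k$, $b:=b_k$.
\begin{itemize}
\item[(1)] $(a_n+b_n)$ has width $V+W$.
\item[(2)] If $(a_n)$ is positive and not doubling, then $a^{-1}V\subset\oo$ and $(\log a_n)$ has width $a^{-1}V$.
\item[(3)] If $V\subset\oo$, then $(\exp a_n)$ has width $\exp(a)V$.
\item[(4)] If both sequences are positive, then $(a_nb_n)$ has a width. If $(a_nb_n)$ is not doubling, this width is $bV+aW$.
\end{itemize}
\end{lem}

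\pf (1): We may assume $V\subset W$. For $n\ge k$ we have $a+b_n\le a_n+b_n\in a+b+W$, and the $a+b_n$ are cofinal in this coset.

(2): If $a\in V$, then the sequence is cofinal in $V$ and hence doubling. So $a^{-1}V\subset\oo$, and $\log$ is an increasing bijection from $a+V=a(1+a^{-1}V)$ onto $\log a+a^{-1}V$.

(3): The function $\exp$ is an increasing bijection from $a+V$ onto $\exp(a)(1+V)$.

(4): If $(a_nb_n)$ is doubling, use Remark \ref{2.2}(3). Otherwise neither factor is doubling. By (2) and (1) the sequence $(\log(a_nb_n))$ has width $a^{-1}V+b^{-1}W\subset\oo$. Now apply (3). \epf

\subsection{Proof of Theorem A}

Call a subgroup a {\bf $D$-group} if it is generated by a subset of $D$, possibly empty. The sum of two $D$-groups is the larger one. If $W$ is a $D$-group and $d$ lies in the class of an element of $D$, then $dW$ is a $D$-group. In this language Theorem A reads as follows.

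\medskip
\noindent{\bf Theorem A}\\
{\it Every sequence in $S$ has a width which is a $D$-group.}
\medskip

\pf Suppose not, and let $(f_n)$ be a counterexample with least cut $A$. It is not doubling, by Remark \ref{2.2}(3) and $S\subset D$.

Let $U$ be the subgroup generated by $D\cap\St(A)$. By Remark \ref{2.2}(2) the sequence does not lie eventually in one coset of $U$. So we may assume that the cosets $f_n+U$ increase strictly. Replace each $f_n$ by the least element of $S\cap(f_n+U)$. This does not change the cut.

Passing to a subsequence, we may assume that all $f_n$ have the same one of the three forms in Remark \ref{1.1}(2), and that both constituents increase weakly with $n$.

\medskip
{\bf Case 1:} $f_n=p_n+q_n$. We have $q_0\notin U$, since otherwise $p_0$ would be a smaller element of $S\cap(f_0+U)$. As $q_0\in D$, it follows that $q_0\notin\St(A)$. Hence $A-q_0$ is a proper subset of $A$, and it contains the cut of $(p_n)$. By symmetry the cut of $(q_n)$ is also smaller than $A$. So both sequences have $D$-groups as widths. By Lemma \ref{2.3}(1) so does $(f_n)$, a contradiction.

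\medskip
In the other two cases the constituents are at most $f_n/2$. Since $(f_n)$ is not doubling, there is $i$ with $f_n/2<f_i$ for all $n$, and we may take $i$ with $f_i<f_{i+1}$. So both sequences of constituents have cuts smaller than $A$. Let the $D$-groups $V$ and $W$ be their widths.

\medskip
{\bf Case 2:} $f_n=p_nq_n$. By Lemma \ref{2.3}(4) the sequence $(f_n)$ has width $q_kV+p_kW$ for large $k$. This is a $D$-group, a contradiction.

\medskip
{\bf Case 3:} $f_n=h_n^{g_n}$, where $(h_n)$ has width $V$ and $(g_n)$ has width $W$. Put $H:=h_k$ and $G:=g_k$ for large $k$. Neither $(h_n)$ nor $(\log f_n)$ is doubling, since otherwise $(f_n)$ would be. By Lemma \ref{2.3}(2) and (4) the sequence $\log f_n=g_n\log h_n$ has width
$$W':=GH^{-1}V+(\log H)W.$$
If $1\in W'$, then $(f_n)$ is doubling. So $W'\subset\oo$. By Lemma \ref{2.3}(3) the sequence $(f_n)$ has width
$$H^GW'=GH^{G-1}\,V+H^G(\log H)\,W.$$
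This is a $D$-group by Definition \ref{1.2}(a) and Remark \ref{1.3}(2), a contradiction. \epf

\subsection{Sums of Logarithmic Terms}

\begin{prop}\label{2.4}
Every sequence in $\Lambda$ has a width.
\end{prop}

\pf Suppose not, and let $(\lambda_n)$ be a counterexample with least cut $A$. Put $U:=\St(A)$. As before we may assume that the cosets $\lambda_n+U$ are positive and increase strictly. The sequence is not doubling.

Replace $\lambda_n$ by an element of $\lambda_n+U$ which is a sum of as few elements of $T$ as possible. The cut does not change, and none of the summands lies in $U$. After passing to a subsequence we are in one of two cases.

\medskip
{\bf Case 1:} $\lambda_n=\mu_n+\nu_n$ with sequences $(\mu_n)$, $(\nu_n)$ in $\Lambda\setminus U$. Their cuts are contained in $A-\nu_0$ and $A-\mu_0$, so they are smaller than $A$. Both sequences therefore have a width, and Lemma \ref{2.3}(1) gives a contradiction.

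\medskip
{\bf Case 2:} $\lambda_n=(g_n-j)\log h_n$ with $j$ fixed and sequences $(g_n)$, $(h_n)$ in $S$ as in Definition \ref{1.2}(b). By Theorem A the sequence $(g_n-j)$ has a width. By Lemma \ref{2.3}(4) we get a contradiction once we show that $(\log h_n)$ has a width.

If $(h_n)$ is not doubling, this follows from Theorem A and Lemma \ref{2.3}(2). If $(h_n)$ is doubling and lies eventually in one class, then $(\log h_n)$ has width $\OO$.

In the remaining case we may assume $h_n\prec h_{n+1}$ for all $n$. By Remark \ref{1.3}(3) choose $\mu_n\in\Lambda\cap(\log h_n+\OO)$. The sequences $(\mu_n)$ and $(\log h_n)$ have the same cut. We have $\mu_n\prec\lambda_n$ because $g_n$ is infinite. Since $(\lambda_n)$ is not doubling, there is $i$ with $\mu_n<\lambda_i$ for all $n$. So the cut of $(\mu_n)$ is smaller than $A$, and $(\mu_n)$ has a width. Hence so does $(\log h_n)$. \epf

\section{Order Types}

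\subsection{Preparations}

The next lemma converts information on widths into ordinal bounds. The set $\Delta$ marks certain scales. We assume a bound for each stretch without marked scales and obtain a bound for the whole range.

\begin{lem}\label{3.1}
Let $X\subset\HH$ be well ordered, and suppose that every weakly increasing sequence in $X$ has a width. Let $E_0\subset R_0$ be subgroups, let $\Delta\subset\HH_{>0}$ be well ordered, and let $\kappa=\omega^\alpha$ with $\alpha\ge1$. Suppose that
$$\ot\big(X\cap(a+R)\bmod E\big)<\kappa$$
for all $a\in\HH$ and all subgroups $E_0\subset E\subset R\subset R_0$ with $\Delta\cap R\subset E$. Let $\rho_0$ be the order type of the set of classes of elements of $\Delta\cap(R_0\setminus E_0)$. Then for all $a\in\HH$
$$\ot\big(X\cap(a+R_0)\bmod E_0\big)<\kappa^{\rho_0+1}.$$
\end{lem}

\pf We first show the following.

\medskip
\noindent{\bf Claim}\\
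For all $a$ and all $\mu>0$ we have $\ot(X\cap(a+\mu\OO)\bmod\mu\oo)\le\omega$.

\medskip
\noindent{\bf Proof of the claim:} Otherwise there are $a_0<a_1<\dots<b$ in $X\cap(a+\mu\OO)$ which are pairwise incongruent modulo $\mu\oo$. The width of $(a_n)$ contains $\mu$, so the cut of $(a_n)$ contains $a+\mu\OO$. This contradicts $a_n<b$ for all $n$. \hfill$\blacksquare_{\text{Claim}}$
\medskip

For a subgroup $E_0\subset R\subset R_0$ let $\rho(R)$ be the order type of the set of classes in $\Delta\cap(R\setminus E_0)$. We show by induction on $\rho:=\rho(R)$ that
$$\ot(X\cap(a+R)\bmod E_0)<\kappa^{\rho+1}\quad\text{for all }a.$$
Let $E$ be the subgroup generated by $E_0\cup(\Delta\cap R)$. The cosets of $E$ which meet $X\cap(a+R)$ have some order type $\delta<\kappa$. Since $\kappa^\rho\cdot\delta<\kappa^{\rho+1}$, it suffices to prove
$$\ot(X\cap(b+E)\bmod E_0)\le\kappa^\rho\quad\text{for all }b.$$

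If $\rho=0$, then $E=E_0$ and this is clear.

If $\rho=\rho'+1$, then $E=\mu\OO$ for some $\mu\in\Delta\setminus E_0$. We have $E_0\subset\mu\oo$ and $\rho(\mu\oo)=\rho'$. By the claim and the inductive hypothesis, our order type is a sum of at most $\omega$ many ordinals below $\kappa^\rho$. As $\kappa^\rho$ is a power of $\omega$, this sum is at most $\kappa^\rho$.

If $\rho$ is a limit ordinal, we may assume that $b$ is the least element of $X\cap(b+E)$. This set is the union of its initial segments $X\cap(b+\mu\OO)$ with $\mu\in\Delta\cap(R\setminus E_0)$. Since $\rho(\mu\OO)<\rho$, each of them has order type less than $\kappa^\rho$ modulo $E_0$. \epf

\begin{defn}\label{3.2}
Let $s\ge1$ be a germ. A {\bf window of ratio $s$} is a set
$$\{d\in D\mid \eps\preceq d\preceq s\eps\}$$
with $\eps\in\HH_{>0}$. Let $\beta(s)$ be the supremum, over all windows of ratio $s$, of the order type of the set of classes in the window.
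\end{defn}

\begin{prop}\label{3.3}
Let $s\ge1$.
\begin{itemize}
\item[(1)] For all $a\in\HH$ and $\eps>0$ we have $\ot(S\cap(a+s\eps\OO)\bmod\eps\oo)<\omega^{\beta(s)+1}$.
\item[(2)] $\ot(S\cap s\OO)<\omega^{\beta(s)+1}$.
\end{itemize}
\end{prop}

\pf Let $E\subset R$ be subgroups with $D\cap R\subset E$. We claim that $S\cap(a+R)$ meets only finitely many cosets of $E$. Otherwise it contains an increasing sequence whose members are pairwise incongruent modulo $E$. The width $W$ of this sequence satisfies $W\subset R$ and $W\not\subset E$. So $W$ is not a $D$-group, contrary to Theorem A.

Hence Lemma \ref{3.1} applies with $X=S$, $\Delta=D$ and $\kappa=\omega$. For (1) take $E_0=\eps\oo$ and $R_0=s\eps\OO$. For (2) take $E_0=\{0\}$ and $R_0=s\OO$. In both cases $D\cap(R_0\setminus E_0)$ is a window of ratio $s$; in (2) this uses that the elements of $D$ are $\geq 1$. \epf

\subsection{From the Ratio $s$ to the Ratio $e^s$}

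In this subsection we fix a positive infinite germ $s$ and put
$$\beta:=\beta(s),\qquad \kappa:=\omega^{(\beta+1)\cdot\omega}.$$
The exponent $(\beta+1)\cdot\omega$ is a power of $\omega$. So the ordinals below $\kappa$ are closed under $\oplus$ and $\otimes$. Moreover $\omega^{\beta+1}<\kappa$.

\begin{rem}\label{3.4}
If $\ot(\Lambda\cap(a+s\OO)\bmod\OO)\le\gamma$ for all $a\in\HH$, then $\beta(e^s)\le\gamma$.
\end{rem}

\pf If $\eps\preceq d\preceq e^s\eps$, then $\log d\in\log\eps+s\OO$. Two positive germs lie in the same class if and only if their logarithms are congruent modulo $\OO$. Now use Remark \ref{1.3}(3). \epf

Call a pair of subgroups $(E,R)$ {\bf admissible} if
$$\OO\subset E\subset R\subset s\OO\qquad\text{and}\qquad\Gamma\cap R\subset E.$$

\begin{prop}\label{3.5}
If $(E,R)$ is admissible, then $\ot(\Lambda\cap(a+R)\bmod E)<\kappa$ for all $a\in\HH$.
\end{prop}

\pf We may assume $a\in\Lambda$. We use induction on $a$ along $\Lambda$, for all admissible pairs at once.

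\medskip
{\bf Step 1: Reduction to one term.} By Remark \ref{1.3}(2) we have $T\cap R\subset E$. So modulo $E$ every element of $\Lambda$ is a sum of elements of $T\setminus R$. By Fact 2, applied in $\HH/R$, there are only finitely many tuples $(b_1+R,\dots,b_k+R)$ with $b_i\in T\setminus R$ whose sum is $a+R$. Each of these $b_i$ satisfies $b_i\preceq a$.

Thus the image of $\Lambda\cap(a+R)$ in $\HH/E$ is a finite union of sum sets of images of sets $T\cap(b_i+R)$. By Fact 3 it suffices to show
$$\ot(T\cap(b+R)\bmod E)<\kappa\qquad\text{for }b\in T\setminus R\text{ with }b\preceq a.$$

\medskip
{\bf Step 2: Separation of the two factors.} All but finitely many elements of $T$ have the form $(g-j)\log h$. We may fix $j$. Note that $b+R=b(1+b^{-1}R)$ and $b^{-1}R\subset\oo$. Apply Fact 2 in the multiplicative group $\HH_{>0}/(1+b^{-1}R)$. It shows that if $(g-j)\log h\in b+R$, then there are only finitely many possibilities for the cosets of $g-j$ and $\log h$.

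Fix one possibility, and let $(G,H)$ be a pair $(g,h)$ which realizes it. Let $P$ be the set of infinite $g\in S$ with $g-j$ in the coset of $G-j$. Let $Q$ be the set of $h\in S\setminus\{1\}$ with $\log h$ in the coset of $\log H$. Since $b\sim G\log H$, all $g\in P$ and $h\in Q$ satisfy
$$g\sim G,\qquad \log h\sim\log H,\qquad g\in G+(\log H)^{-1}R,\qquad \log h\in\log H+G^{-1}R.$$
We have the identity
$$(g-j)\log h-(g'-j)\log h'=(g-g')\log h+(g'-j)(\log h-\log h').$$
It shows that $(g-j)\log h$ modulo $E$ is a weakly increasing function of $g$ modulo $(\log H)^{-1}E$ and of $\log h$ modulo $G^{-1}E$. By Fact 3 it remains to prove
$$\ot\big(P\bmod(\log H)^{-1}E\big)<\kappa\qquad\text{and}\qquad\ot\big(\log Q\bmod G^{-1}E\big)<\kappa.$$

\medskip
{\bf Step 3: The exponent.} Put $\eps:=1/\log H$. Then $P\subset S\cap(G+s\eps\OO)$ and $\eps\oo\subset\eps E$. So the first inequality follows from Proposition \ref{3.3}(1).

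\medskip
{\bf Step 4: The base.} Suppose first that $G\notin R$. Then $G^{-1}R\subset\oo$. With $\eps:=H/G$ we get
$$Q\subset H(1+G^{-1}R)\subset H+s\eps\OO.$$
If $h,h'\in Q$ are congruent modulo $\eps\oo$, then $\log h-\log h'\in G^{-1}\oo\subset G^{-1}E$. So the second inequality follows from Proposition \ref{3.3}(1) as well.

Now suppose that $G\in R$. Since $G\in\Gamma$, admissibility gives $G\in E$. Hence
$$\OO\subset G^{-1}E\subset G^{-1}R\subset s\OO.$$
Since $G\Gamma\subset\Gamma$, we also have $\Gamma\cap G^{-1}R\subset G^{-1}E$. So the pair $(G^{-1}E,G^{-1}R)$ is admissible.

Choose $a'\in\Lambda\cap(\log H+\OO)$. By Remark \ref{1.3}(3) every element of $\log Q$ is congruent modulo $\OO$ to an element of $\Lambda\cap(a'+G^{-1}R)$. As $G$ is infinite, we have $a'\prec G\log H\sim b\preceq a$, and so $a'<a$. The inductive hypothesis gives the second inequality. \epf

\begin{prop}\label{3.6}
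Let $n\ge2$. If $\beta(s)<\omega_n$, then $\beta(e^s)<\omega_{n+1}$.
\end{prop}

\pf By Propositions \ref{2.4} and \ref{3.5}, Lemma \ref{3.1} applies with $X=\Lambda$, $\Delta=\Gamma$, $E_0=\OO$ and $R_0=s\OO$. Together with Remark \ref{3.4} this gives
$$\beta(e^s)\le\kappa^{\rho+1}=\omega^{(\beta+1)\cdot\omega\cdot(\rho+1)},$$
where $\rho$ is the order type of the infinite classes in $\Gamma\cap s\OO$.

The set $\Gamma$ is a finite union of sets $\theta S$ with $\theta\ge1$. The set $S\cap s\OO$ is contained in a window of ratio $s$. So by Fact 3 the ordinal $\rho$ is at most a natural sum of finitely many copies of $\beta$. For $n\ge2$ the ordinals below $\omega_n$ include $\omega$ and are closed under $\oplus$ and $\otimes$. Hence $(\beta+1)\cdot\omega\cdot(\rho+1)<\omega_n$. \epf

\subsection{Proof of Theorem B}

\noindent{\bf Theorem B}\\
{\it The set $S(\Sigma)$ has order type $\eps_0$.}
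\medskip

\pf We begin with the upper bound. By Fact 4(2) choose $m$ such that $\log\sigma$ and $\log\log\sigma$ lie in $\TT_m$ for all $\sigma\in\Sigma$.

\medskip
\noindent{\bf Claim}\\
$\beta(\ell_m)\le1$.

\medskip
\noindent{\bf Proof of the claim:} The set $Y:=\exp(\TT_m)$ is contained in $\TT_m$. It contains $1$, $\sigma$ and $\log\sigma$ for $\sigma\in\Sigma$, and it is closed under products. If $g,h\in Y$, then $h^g$ and $h^{g-1}$ lie in $Y$. If $p\ge q$ lie in $Y$, then
$$\log(p+q)=\log p+\log(1+q/p)\in\TT_m,$$
so $p+q\in Y$. Hence $D\subset Y$.

Let $d\prec d'$ be elements of $D$. Then $\log(d'/d)$ is a positive infinite element of $\TT_m$, so it exceeds $\ell_m^r$ for some $r>0$. Therefore $d'/d\succ\ell_m$. Thus a window of ratio $\ell_m$ meets at most one class. \hfill$\blacksquare_{\text{Claim}}$
\medskip

Put $s_n:=\exp_n(\ell_m)$. By the claim and Proposition \ref{3.6} we have $\beta(s_n)<\omega_{n+2}$ for all $n\in\N_0$. By Proposition \ref{3.3}(2) we get $\ot(S\cap s_n\OO)<\omega_{n+3}$. The sets $S\cap s_n\OO$ are initial segments whose union is $S$. So $\ot(S)\le\eps_0$.

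The lower bound is Skolem's. Fix $\sigma\in\Sigma$. Define $\varphi(\alpha)$ for $\alpha<\eps_0$ through the Cantor normal form, by $\varphi(0):=0$ and
$$\varphi(\omega^{\alpha_1}+\dots+\omega^{\alpha_r}):=\sigma^{\varphi(\alpha_1)}+\dots+\sigma^{\varphi(\alpha_r)}\qquad(\alpha_1\ge\dots\ge\alpha_r).$$
Then $\varphi(\alpha)\in S$ for $\alpha>0$. We show by induction on $\alpha'$ that $\alpha<\alpha'$ implies $\varphi(\alpha)+1\le\varphi(\alpha')$. Cancel the common initial part of the two normal forms. If nothing remains of $\alpha$, the inequality is clear. Otherwise the first remaining exponents satisfy $\alpha_i<\alpha_i'$. Then $\sigma^{\varphi(\alpha'_i)}\ge\sigma\cdot\sigma^{\varphi(\alpha_i)}$, which is $\succ$ the remaining part of $\varphi(\alpha)$. So $\varphi$ is strictly increasing and $\ot(S)\ge\eps_0$. \epf

\subsection{A Preparation for Skolem Functions and the Proof of Theorem C}

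From now on $\Sigma=\{x\}$ and $\ell:=\log x$.

Skolem functions take integer values at large integers. So a bounded difference of two elements of $\Sk\cup\{0\}$ is an integer. Indeed, it has a limit and equals this limit at all large integers, and a nonzero germ in $\HH$ does not have arbitrarily large zeros.

We filter $\Sk$ by the number of nested exponentiations, in analogy with the exponential number of \cite{Op}. Let $S_0$ be the set of nonzero polynomials in $x$ with coefficients in $\N_0$. Let $S_{e+1}$ be the closure under sums and products of $S_e$ and the powers $h^g$ with $g,h\in S_e$, $h\ge2$ and $g$ infinite. By Remark \ref{1.1}(2) we have $\Sk=\bigcup_eS_e$.

Let $\MM_e$ be the multiplicative group generated by the leading monomials of the elements of $S_e$. Let $F_e$ be the field of series in $\TT$ with support in $\MM_e$. By Fact 4(1) it is closed under $\exp$ of elements $\prec1$ and under $\log$ of positive elements $\asymp1$.

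\begin{prop}\label{3.7}
For every $e\in\N_0$ the following holds.
\begin{itemize}
\item[(1)] Every $f\in S_e$ lies in $F_e$, all its monomials are $\ge1$, and
$$\log f=A+B\ell\qquad\text{with }A\in F_e\text{ and }B\in S_e\cup\{0\}.$$
\item[(2)] Every $\mathfrak m\in\MM_e$ with $\log\mathfrak m\preceq\ell$ is an integer power of $x$.
\end{itemize}
\end{prop}

\pf For fixed $e$, the property in (1) passes from $p,q\in S_e$ to $pq$ and to $p+q$. For the sum use $\log(p+q)=\log p+\log(1+q/p)$, where $p\ge q$. The property holds for $1$ and $x$, and $\MM_0=x^{\Z}$. This settles $e=0$. Assume now that (1) and (2) hold for $e$.

\medskip
(1): It suffices to treat $f=h^g$ with $g,h\in S_e$, $h\ge2$ and $g$ infinite. Write $\log h=A+B\ell$ as in (1). Then
\begin{equation}\label{eq}
\log f=gA+gB\ell,\qquad gA\in F_e,\quad gB\in S_e\cup\{0\}.
\end{equation}
All monomials of $gB$ are $\ge1$, so $gB\ell$ is purely infinite. Let $u$ be the part of $\log f$ with monomials $<1$. It is also the corresponding part of $gA$, so $u\in F_e$. By Fact 4(1) we have $f=c\,\mathfrak m\exp(u)$ with $c\in\R_{>0}$, where $\mathfrak m\in\MM_{e+1}$ is the leading monomial of $f$. Hence $f\in F_{e+1}$.

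Let $\mathfrak N$ be the group of monomials $\mathfrak n$ such that $(gh)^{-N}\preceq\mathfrak n\preceq(gh)^N$ for some $N\in\N$. The supports of $g$ and $h$ lie in $\mathfrak N$, because their monomials are $\ge1$. Write $h=c'\mathfrak n(1+v)$ with $c'\in\R_{>0}$, $v\prec1$ and leading monomial $\mathfrak n$. The series $\log\mathfrak n$ is purely infinite and $\preceq h$, and the support of $v$ lies in $\mathfrak N$. So the support of $\log h$ lies in $\mathfrak N$. The same then holds for $g\log h$, for $u$ and for $\exp(u)$.

On the other hand $\mathfrak m\asymp h^g\succ(gh)^N$ for all $N$. Thus all monomials of $f=c\,\mathfrak m\exp(u)$ are $>1$.

\medskip
(2): Every element of $S_{e+1}$ lies in the class of a product of elements of $S_e$ and of powers as above. Let $\mathfrak m\in\MM_{e+1}$. By (1) for $e$ and by \eqref{eq} we obtain
$$\log\mathfrak m\in A+B\ell+\OO,$$
where $A\in F_e$ and $B\in F_e$ is a difference of two elements of $S_e\cup\{0\}$.

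By (2) for $e$, no $\mathfrak n\in\MM_e$ satisfies $1<\mathfrak n\le\ell$. In particular $\ell\notin\MM_e$, so $A$ and $B\ell$ have disjoint supports. If $\log\mathfrak m\preceq\ell$, it follows that $A\preceq\ell$ and $B\preceq1$. Hence $A\preceq1$ and $B\in\Z$. Therefore $\mathfrak m\asymp x^B$, that is, $\mathfrak m=x^B$. \epf

\begin{prop}\label{3.8}
For all $k\in\N$ we have $\beta(\exp(x^k))\le\omega^{2k+2}$.
\end{prop}

\pf Let $\MM:=\bigcup_e\MM_e$. By Proposition \ref{3.7}(1) the support of every element of $T$ lies in $\MM\cup\MM\ell\cup\{\log\ell\}$. The same then holds for every difference $\lambda-\lambda'$ of elements of $\Lambda$.

Suppose that $1\prec\lambda-\lambda'\preceq x^k$. By Proposition \ref{3.7}(2) the leading monomial of $\lambda-\lambda'$ belongs to
$$\Delta:=\{\log\ell\}\cup\{x^i\mid1\le i\le k\}\cup\{x^i\ell\mid0\le i<k\}.$$
So if $\OO\subset E\subset R\subset x^k\OO$ are subgroups with $\Delta\cap R\subset E$, then each set $\Lambda\cap(a+R)$ meets at most one coset of $E$.

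By Proposition \ref{2.4} we may apply Lemma \ref{3.1} with $X=\Lambda$, $E_0=\OO$, $R_0=x^k\OO$, $\kappa=\omega$ and $\rho_0=2k+1$. Remark \ref{3.4} finishes the proof. \epf

\begin{lem}\label{3.9}
Let $n\ge1$ and $f\in\Sk$. Then $f<2_n(x)$ if and only if $f\le\exp_{n-1}(x^k)$ for some $k\in\N$.
\end{lem}

\pf An induction on $n$ gives $\exp_{n-1}(x^k)\prec2_n(x)$. This proves one direction.

For the other direction we show that for every $f\in\Sk\setminus\{1\}$ there is $g_f\in\Sk$ with
$$2^{g_f}\le f\qquad\text{and}\qquad\log f\preceq g_f\,\ell.$$
Take $g_2=g_x=1$. For a sum or product of $p\ge q$ with $p\ge2$ take $g_p$. For a power $h^g$ take $g_h\,g$.

Now use induction on $n$; we may assume $f\ne1$. If $f<2^x$, then $g_f<x$. Every infinite Skolem function is $\ge x$ by Remark \ref{1.1}(2). So $g_f\in\N$, and $f\le x^k$ for some $k$.

If $f<2_{n+1}(x)$, then $g_f<2_n(x)$, so $g_f\le\exp_{n-1}(x^k)$ for some $k$. Hence $\log f\preceq\ell\exp_{n-1}(x^k)\prec\exp_{n-1}(x^{k+1})$. \epf

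\noindent{\bf Theorem C}\\
{\it For every $n\in\N_0$ the set of Skolem functions below $2_n(x)$ has order type $\omega_{n+1}$.}
\medskip

\pf The Skolem functions below $x$ are the positive integers. Every power $h^g$ with $h\ge2$ and $g$ infinite is $\ge2^x$. So the Skolem functions below $2^x$ are the elements of $S_0$, which have order type $\omega^\omega$. This settles $n\le1$.

Let $n\ge2$. By Proposition \ref{3.8} we have $\beta(\exp(x^k))<\omega_2$. By Proposition \ref{3.6} it follows that $\beta(\exp_{n-1}(x^k))<\omega_n$. Proposition \ref{3.3}(2) gives
$$\ot\big(\Sk\cap\exp_{n-1}(x^k)\,\OO\big)<\omega_{n+1}\qquad\text{for all }k\in\N.$$
By Lemma \ref{3.9} these initial segments exhaust the Skolem functions below $2_n(x)$. So the order type in question is at most $\omega_{n+1}$.

For the lower bound take the map $\varphi$ from the proof of Theorem B with $\sigma=x$. We claim that for $n\geq 1$ and $\alpha<\omega_{n+1}$ there is $k$ with $\varphi(\alpha)\le\exp_{n-1}(x^k)$. For $n=1$ the germ $\varphi(\alpha)$ is a polynomial. The inductive step follows from
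$$r\,x^{\exp_{n-1}(x^k)}\le\exp_n(x^{k+1})\qquad(r\in\N).$$
By Lemma \ref{3.9} the map $\varphi$ therefore embeds the nonzero ordinals below $\omega_{n+1}$ into the Skolem functions below $2_n(x)$. \epf

Theorem C gives the position of each tower $2_n(x)$ in $\Sk$. For a function between two towers, such as $2^{x^x}$, we obtain only bounds. The proofs use the ordering of $\HH$ as given, and they do not address the separate question whether the ordering of $\Sk$ is decidable.

\end{document}
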